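\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\Erel}{E_{\mathrm{rel}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Chern--Simons droplets and the mKdV curve flow]{Convergence of Chern--Simons--Ginzburg--Landau droplets\\ to the modified KdV curve flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
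We study the Chern--Simons--Ginzburg--Landau equations of Zhang, Hansson and Kivelson, or equivalently Manton's Schr\"odinger--Chern--Simons system, for couplings at which the fluid separates from the vacuum. We prove that, as the width of the edge vanishes, its normal velocity becomes a multiple of the arclength derivative of its curvature. The curvature then solves the modified Korteweg--de Vries equation. This holds for smooth solutions with arbitrary well-prepared data, until the limiting curves first touch, and requires no energy convergence hypothesis at positive times. The proof combines a $\Gamma$-convergence theorem under the Gauss constraint, a quantitative estimate for first variations, and a weak-strong uniqueness principle for the limiting flow.
\end{abstract}
\maketitle

\section{Introduction}

A planar electron fluid in a strong magnetic field can form incompressible droplets, whose slow dynamics takes place at the edge. Attracting vortices in a thin superconductor behave similarly once they have merged into normal domains. In the conservative models of these systems, surface tension does not make the edge shrink but drives dispersive waves along it. The physics literature describes these waves by evolution laws for a sharp curve. The purpose of this paper is to derive such a law from the underlying field equations.

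On the torus $\T=\R^2/\Z^2$ we consider an order parameter $\psi$ and a gauge potential $(A_0,A)$, and we write
\[
D=\nabla-iA,\qquad D_t=\partial_t-iA_0,\qquad \rho=|\psi|^2,\qquad j=\im(\bar\psi D\psi).
\]
The \emph{Chern--Simons--Ginzburg--Landau equations} of Zhang, Hansson and Kivelson \cite{ZHK} are
\begin{equation}\label{eq:CS}
\left\{\begin{aligned}
i\eps D_t\psi&=-D\cdot D\psi-\frac{\kappa}{\eps^2}(1-\rho)\psi,\\
\curl A&=\frac{1-\rho}{2\eps^2},\\
\partial_tA-\nabla A_0&=\frac{1}{\eps^3}\,j^\perp .
\end{aligned}\right.
\end{equation}
The second equation is the Gauss law. The small parameter $\eps$ appears because the unscaled system is observed at lengths $\eps^{-1}$ and times $\eps^{-3}$. Replacing $A_0$ by $A_0+\eps^{-1}\curl A$ turns \eqref{eq:CS} into Manton's model of vortex dynamics \cite{Manton}, with coupling $\lambda=2\kappa-1$. We assume throughout that
\[
-1<\kappa<1 .
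\]
This is the interval between the two self-dual couplings, and it contains the whole type-I range $0<\lambda<1$ of Manton's model. Solutions conserve the energy
\begin{equation}\label{eq:energy}
E_\eps[\psi,A]:=\int_{\T}\eps|D\psi|^2-\frac{\kappa}{2\eps}\rho(1-\rho)\de x ,
\end{equation}
which is the Hamiltonian minus a multiple of the vortex number.

At the static level, we show that bounded energy forces $\rho$ to approach the characteristic function of a set $\Omega$, and that $E_\eps$ $\Gamma$-converges to $\sigma$ times the perimeter, for a constant $\sigma=\sigma(\kappa)>0$ (see Theorem \ref{thm:gamma}). The expected evolution is the \emph{mKdV curve flow}, also called the geometric Airy flow \cite{GP,Terng},
\begin{equation}\label{eq:flow}
V=2\sigma\,\partial_sk\qquad\text{on }\partial\Omega(t).
\end{equation}
Here $V$ is the velocity along the inner normal, $k$ is the curvature (positive for a disk), and the arclength $s$ runs with $\Omega$ on its left. With a suitable tangential velocity, the curvature solves the modified Korteweg--de Vries equation $\partial_tk=2\sigma(\partial_s^3k+\frac32k^2\partial_sk)$.

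Our main result confirms this expectation (see Theorem \ref{thm:main}). Let $\Omega(t)$, $t\in[0,T]$, evolve smoothly by \eqref{eq:flow}, with perimeter $L$. If smooth solutions of \eqref{eq:CS} satisfy $\rho_\eps(0)\to\chi_{\Omega(0)}$ in $L^1$ and $\limsup E_\eps\le\sigma L+\Delta$, then
\begin{equation}\label{eq:main}
\limsup_{\eps\to0}\ \sup_{t\in[0,T]}\|\rho_\eps(t)-\chi_{\Omega(t)}\|_{L^1(\T)}\le C\sqrt\Delta .
\end{equation}
Data with $\Delta=0$ exist for every $\Omega(0)$. No symmetry, connectedness or closeness to a disk is required. For arbitrary data of bounded energy, we obtain subsequential convergence to a generalized solution of \eqref{eq:flow}, also beyond self-contact (see Theorem \ref{thm:conv}).

The main obstacle is that the optimal transition layer is not known. The one-dimensional problem, linearized at $\rho=1$, has the characteristic equation $z^4-2\kappa z^2+1=0$, whose roots are not real. One therefore expects an oscillating profile. We have no sharp Modica--Mortola inequality and no equipartition identity, which are the usual tools for identifying the limiting stress. Instead we use that area-preserving linear maps preserve the Gauss law. Applying the $\Gamma$-liminf inequality after each such map determines the trace-free stress up to the square root of the energy defect (see Theorem \ref{thm:var}). A square root is too large for a Gronwall argument. However, \eqref{eq:flow} can be realized by a motion that does not stretch the curve. This allows us to construct a calibration whose velocity field has no strain on the interface, and the error becomes linear in the relative energy.

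We now place these results in the literature. Goldstein and Petrich \cite{GP} identified \eqref{eq:flow} as an integrable motion of closed curves preserving length and area. Wexler and Dorsey \cite{WD} obtained it for quantum Hall droplets by a local induction approximation in a hydrodynamic model with a sharp edge. Effective theories of freely moving quantum Hall interfaces are developed in \cite{TY,Ma}. These derivations are formal. On the rigorous side, the Cauchy problem for Manton's system is treated in \cite{Dem,Zhao}. Demoulini and Stuart \cite{DS} justified the adiabatic motion of a fixed number of vortices as $\lambda\to1$. In our regime the coupling is fixed and the vortex number is of order $\eps^{-2}$. The closest static result is the $\Gamma$-convergence theorem of Cosenza, Goldman and Zilio \cite{CGZ} for type-I superconductors, where there is no Gauss constraint. To our knowledge, no interface law had been derived rigorously from \eqref{eq:CS}, even under an energy convergence hypothesis of the kind introduced in \cite{LS}.

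Several of our tools have predecessors. The relative energy follows Jerrard and Smets \cite{JS}, who proved weak-strong uniqueness for the binormal flow, and the calibration method of Fischer, Hensel, Laux and Simon \cite{FHLS}. For Allen--Cahn equations, diffuse versions appear in \cite{FLS,FM}. Velocity extensions with vanishing normal and shear strain are used by Fischer and Marveggio \cite{FM}. Convergence of first variations under convergence of energies goes back to Luckhaus and Modica \cite{LM}, and Sandier and Serfaty \cite{SS} extracted information on the Ginzburg--Landau stress from lower bounds in varying metrics.

We do not obtain a rate in $\eps$, and $\sigma$ is given by a cell formula rather than in closed form. The uniqueness argument uses conservation of length, so it does not cover general external potentials.

\subsection*{Overview}
Section \ref{sec:setting} fixes the setting and defines $\sigma$. Section \ref{sec:static} treats the limits of the energies and of their first variations. In Section \ref{sec:conv} we pass to the limit in \eqref{eq:CS}. Section \ref{sec:ws} contains the weak-strong uniqueness principle and the proof of \eqref{eq:main}. Well-prepared data are constructed in Appendix \ref{sec:rec}.

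\section{Mathematical setting}\label{sec:setting}

\subsection{Notation}
We set $a^\perp=(-a_2,a_1)$, $\nabla^\perp\zeta=(\nabla\zeta)^\perp$, $\curl Y=\partial_1Y_2-\partial_2Y_1$ and $(\nabla Y)_{lm}=\partial_mY_l$. Matrices carry the Frobenius norm and the scalar product $S:S'$. For a function $\zeta$, the symmetric part of $\nabla\nabla^\perp\zeta$ is denoted by $S_\zeta$. It is trace-free, and it vanishes exactly where $\nabla^2\zeta$ is a multiple of the identity.

For $\chi\in BV(\T;\{0,1\})$ we write $\nabla\chi=n|\nabla\chi|$, so that $n$ is the inner normal, and $P(\chi)=|\nabla\chi|(\T)$. We refer to \cite{AFP} for sets of finite perimeter. A \emph{smooth set} is an open set $\Omega\subset\T$ with nonempty smooth boundary, lying locally on one side of it. On $\partial\Omega$, the unit tangent $\tau$ and the inner normal $n_\Omega=\tau^\perp$ satisfy $\partial_s\tau=kn_\Omega$ and $\partial_sn_\Omega=-k\tau$. Constants $c,C>0$ are independent of $\eps$ and may vary between occurrences.

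\subsection{Setting}
A \emph{configuration} $(\psi,A)$ on an open subset of $\R^2$, of a flat cylinder or of $\T$ consists of a Hermitian line bundle, a smooth unitary connection, locally written $D=\nabla-iA$, and a smooth section $\psi$. It is \emph{$\eps$-admissible} if it satisfies the Gauss law in \eqref{eq:CS}. On $\T$ the degree $N$ of the bundle is not prescribed. It is related to the mass by $\int_{\T}(1-\rho)\de x=4\pi\eps^2N$. Besides $\rho$ and $j$ we use the gauge invariant quantities
\[
J:=2\im(\overline{D_1\psi}D_2\psi),\qquad (\Pi_\eps)_{lm}:=\eps\re(\overline{D_l\psi}D_m\psi).
\]

The integrand of \eqref{eq:energy} need not be nonnegative. We correct this by a weighted form of Bogomolny's identity \cite{Bog}. Put $\delta:=(1-|\kappa|)/2\in(0,\frac12]$ and
\[
h(\rho):=\kappa\rho+\delta\frac{\rho(1-\rho)}{1+\rho},\qquad
w(\rho):=\frac\delta2\frac{\rho(1-\rho)^2}{1+\rho},\qquad
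\Theta(\rho):=\int_0^\rho\sqrt{\frac{w(r)}r}\de r .
\]
The function $\Theta$ is an increasing homeomorphism of $[0,\infty)$. For any configuration, admissible or not, we define
\begin{equation}\label{eq:density}
e_\eps:=\eps\big(|D\psi|^2-h'(\rho)J\big)+\frac1\eps w(\rho).
\end{equation}

\begin{lemma}[Nonnegative energy density]\label{lem:density}
Every configuration satisfies
\begin{equation}\label{eq:coercive}
\delta\eps|D\psi|^2+\frac{w(\rho)}\eps\le e_\eps\le2\eps|D\psi|^2+\frac{w(\rho)}\eps,
\qquad |\nabla\Theta(\rho)|\le\delta^{-1/2}e_\eps .
\end{equation}
For $\eps$-admissible configurations on $\T$ we have $E_\eps=\int_{\T}e_\eps\de x$.
\end{lemma}

\begin{proof}
Since $h'=\kappa+\delta(2(1+\rho)^{-2}-1)$, we have $|h'|\le1-\delta$. Together with $|J|\le|D\psi|^2$, this gives the bounds on $e_\eps$. The last inequality in \eqref{eq:coercive} follows from $|\nabla\rho|\le2\sqrt\rho\,|D\psi|$ and Young's inequality.

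Direct computation gives $\curl j=J-\rho\curl A$ and $\partial_1\rho\,j_2-\partial_2\rho\,j_1=\rho J$. As $h(\rho)/\rho$ is smooth on $[0,\infty)$, we deduce
\[
\curl\Big(\frac{h(\rho)}\rho j\Big)=h'(\rho)J-h(\rho)\curl A .
\]
By the Gauss law, the integrand of \eqref{eq:energy} equals $e_\eps$ plus $\eps$ times this curl.
\end{proof}

\begin{remark}[Changes of variables]\label{rem:pullback}
Pull a configuration back by a smooth map with Jacobian determinant $1$. Then $\rho$, $J$ and $\curl A$ transform as scalars, so admissibility is preserved. For a linear map $y\mapsto My$ with $\det M=1$, the new energy density at $y$ is
\begin{equation}\label{eq:pullback}
\big(e_\eps+(MM^{\mathsf T}-\mathrm{Id}):\Pi_\eps\big)(My).
\end{equation}
Pulling back by $y\mapsto ry$ turns an $\eps$-admissible configuration into an $\eps/r$-admissible one and divides the energy by $r$.
\end{remark}

Let $Q=(-\frac12,\frac12)^2$. The \emph{surface tension} is
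\begin{equation}\label{eq:sigma}
\sigma:=\inf\Big\{\liminf_{\eps\to0}\int_Qe_\eps\de x\ :\ \rho_\eps\to\chi_{\{x_2>0\}}\text{ in }L^1(Q)\Big\},
\end{equation}
where the infimum runs over all sequences $\eps\to0$ and all $\eps$-admissible configurations on $Q$. It is attained, by a diagonal argument. By \eqref{eq:coercive} we have $\sigma\ge\sqrt\delta\,\Theta(1)>0$. To see that $\sigma<\infty$, take a smooth $f$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and use
\[
\psi=f(x_2/\eps),\qquad A=\Big(\frac1{2\eps}\int_{x_2/\eps}^\infty(1-f^2)\de r,\ 0\Big).
\]

\section{Convergence of energies and first variations}\label{sec:static}

We first state that, as functionals of the density, the energies $\Gamma$-converge to $\sigma P$. The upper bound is formulated for smooth sets, from which it extends by density.

\begin{theorem}[Convergence of energies]\label{thm:gamma}
For $\eps$-admissible configurations on $\T$, the following holds as $\eps\to0$.
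\begin{enumerate}
\item \emph{(Compactness).} If $\sup E_\eps<\infty$, then a subsequence of $\rho_\eps$ converges in $L^1$ to some $\chi\in BV(\T;\{0,1\})$.
\item \emph{(Lower bound).} If $\rho_\eps\to\chi\in BV(\T;\{0,1\})$ in $L^1$, then $\liminf E_\eps\ge\sigma P(\chi)$.
\item \emph{(Well-prepared data).} For every smooth set $\Omega$ there are $\eps$-admissible configurations, defined for all small $\eps$, with $\rho_\eps\to\chi_\Omega$ in $L^1$ and $E_\eps\to\sigma P(\chi_\Omega)$.
\end{enumerate}
\end{theorem}

The first variation of $E_\eps$ along the flow of $\nabla^\perp\zeta$ is $-2\int S_\zeta:\Pi_\eps\de x$. That of $\sigma P$ is $-\sigma\int n\cdot S_\zeta n\de|\nabla\chi|$. The next theorem compares the two, even when energy is lost in the limit.

\begin{theorem}[Quantitative convergence of first variations]\label{thm:var}
Consider $\eps$-admissible configurations on $\T$ with $\rho_\eps\to\chi$ in $L^1$ and $E_\eps\to\mathcal E<\infty$. Let $S$ be a continuous field of symmetric trace-free matrices with $|S|\le1$. Then
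\begin{multline}\label{eq:var}
\limsup_{\eps\to0}\Big|\int_{\T}S:\Pi_\eps\de x-\frac\sigma2\int_{\T}n\cdot Sn\de|\nabla\chi|\Big|\\
\le\frac1\delta\Big(\mathcal E-\sigma P(\chi)+\sigma\int_{\T}|S|^2\de|\nabla\chi|\Big).
\end{multline}
\end{theorem}

If $\mathcal E=\sigma P(\chi)$, we may apply \eqref{eq:var} to $\eta S$, divide by $\eta$ and let $\eta\to0$. This shows that the first variations converge.

\subsection{A local lower bound}

\begin{lemma}\label{lem:local}
Consider $\eps$-admissible configurations on an open set $U\subset\R^2$. Suppose that $\rho_\eps\to\chi$ in $L^1_{\mathrm{loc}}(U)$ and that $e_\eps\de x$ converges locally weakly-$*$ to a Radon measure $\mu$. Then $\chi\in BV_{\mathrm{loc}}(U;\{0,1\})$ and $\mu\ge\sigma|\nabla\chi|$.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive}, $w(\rho_\eps)\to0$ in $L^1_{\mathrm{loc}}$ and $\Theta(\min\{\rho_\eps,1\})$ is bounded in $BV_{\mathrm{loc}}$. This gives the first claim.

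For the second we use the blow-up method of \cite{FoM}. Write $\mu=\theta|\nabla\chi|+\mu^s$, with $\mu^s$ singular to $|\nabla\chi|$. With respect to $|\nabla\chi|$, almost every $x_0$ belongs to the reduced boundary, is a Lebesgue point of $\theta$, and satisfies $\mu^s(B_r(x_0))=o(r)$. Fix such a point, let $O$ be the rotation taking $(0,1)$ to $n(x_0)$, and set $Q_r=x_0+rOQ$. By De Giorgi's blow-up theorem, as $r\to0$,
\[
r^{-1}\mu(\overline{Q_r})\to\theta(x_0),\qquad \chi(x_0+rO\,\cdot)\to\chi_{\{x_2>0\}}\text{ in }L^1(Q).
\]
For fixed $r$ we have $\limsup_\eps\int_{Q_r}e_\eps\de x\le\mu(\overline{Q_r})$. Pull the configurations back to $Q$ as in Remark \ref{rem:pullback}, and take a diagonal sequence with $r\to0$ and $\eps/r\to0$. This yields a competitor in \eqref{eq:sigma} with limiting energy at most $\theta(x_0)$. Hence $\theta(x_0)\ge\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gamma} (Convergence of energies)}

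\begin{proof}
For (1) we argue as in \cite{Modica}. The functions $\Theta(\min\{\rho_\eps,1\})$ are bounded in $BV$, so a subsequence of $\min\{\rho_\eps,1\}$ converges almost everywhere. Since $(\rho-1)_+^2\le Cw(\rho)$ and $\int w(\rho_\eps)\de x\le C\eps$, the same subsequence of $\rho_\eps$ converges in $L^1$, and its limit belongs to $BV(\T;\{0,1\})$. Part (2) follows from Lemmas \ref{lem:density} and \ref{lem:local}, after passing to a subsequence and lifting to $\R^2$. Part (3) is proved in Appendix \ref{sec:rec}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:var} (Quantitative convergence of first variations)}

\begin{proof}
Pass to a subsequence that realizes the upper limit and along which $e_\eps\de x$ and $\Pi_\eps\de x$ converge weakly-$*$ to measures $\mu$ and $\Pi$. Then $\mu(\T)=\mathcal E$. By \eqref{eq:coercive} and Lemma \ref{lem:local},
\[
\Pi=\Lambda\mu,\quad \Lambda\ge0,\quad \tr\Lambda\le\frac1\delta,\qquad
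\sigma|\nabla\chi|=\theta\mu,\quad 0\le\theta\le1 .
\]
Where $\theta=0$, let $n$ be any fixed unit vector.

\textit{Step 1 (Lower bounds in all unimodular metrics).}
Let $G$ be a constant symmetric positive definite matrix with $\det G=1$, and set $M=G^{1/2}$. Lift the configurations to $\R^2$, pull them back by $M$, and apply Lemma \ref{lem:local}. The image of $|\nabla(\chi\circ M)|$ under $M$ is $|M^{\mathsf T}n||\nabla\chi|$. In view of \eqref{eq:pullback}, we obtain
\begin{equation}\label{eq:G}
1+(G-\mathrm{Id}):\Lambda\ge\theta\sqrt{n\cdot Gn}\qquad\mu\text{-a.e.}
\end{equation}
By using a countable dense set of matrices, we can take the exceptional set to be independent of $G$.

\textit{Step 2 (Expansion at the identity).}
At a point where \eqref{eq:G} holds, choose $G=(1+|S|^2/2)^{1/2}\,\mathrm{Id}\pm S$. This is allowed because the eigenvalues of $S$ are $\pm|S|/\sqrt2$. Using $\sqrt{1+a}\ge1+\frac a2-\frac{a^2}2$ for $a\ge-1$, we get
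\[
1\pm S:\Lambda+\frac{|S|^2}{4\delta}\ge\theta\Big(1\pm\frac12n\cdot Sn-\frac12|S|^2\Big).
\]
Since $\delta\le\frac12$ and $|S|^2\le1-\theta+\theta|S|^2$, it follows that
\[
\Big|S:\Lambda-\frac\theta2n\cdot Sn\Big|\le1-\theta+\frac{|S|^2}{2\delta}\le\frac1\delta\big(1-\theta+\theta|S|^2\big).
\]
Integration with respect to $\mu$ gives \eqref{eq:var}.
\end{proof}

\section{Convergence analysis of the Hamiltonian flow}\label{sec:conv}

We work with smooth solutions of \eqref{eq:CS} on $\T\times[0,T]$, on a bundle that may depend on $\eps$. For Manton's system with $\lambda>0$ on a closed surface, smooth data satisfying the Gauss law generate a global smooth solution \cite{Dem,DS}. This covers $\frac12<\kappa<1$. For the other values of $\kappa$, our statements apply to any smooth solutions defined on $[0,T]$.

The limit is described by the following notion, in which the motion law may fail by an amount controlled by the lost energy.

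\begin{definition}[Generalized $BV$ solutions]\label{def:weak}
A map $\chi\in C([0,T];L^1(\T))$ with values in $BV(\T;\{0,1\})$ is a generalized $BV$ solution of \eqref{eq:flow} with energy $\mathcal E$ if the following holds.
\begin{enumerate}
\item \emph{(Energy bound).} For all $t$, the defect $\mathcal D(t):=\mathcal E-\sigma P(\chi(t))$ is nonnegative.
\item \emph{(Motion law).} For all $T'\in[0,T]$ and all $\zeta\in C^\infty(\T\times[0,T])$ with $|S_\zeta|\le1$,
\begin{multline}\label{eq:weak}
\bigg|\Big[\int_{\T}\chi\zeta\de x\Big]_0^{T'}-\int_0^{T'}\!\!\int_{\T}\chi\,\partial_t\zeta\de x\de t-2\sigma\int_0^{T'}\!\!\int_{\T}n\cdot S_\zeta n\de|\nabla\chi|\de t\bigg|\\
\le\frac4\delta\int_0^{T'}\Big(\mathcal D+\sigma\int_{\T}|S_\zeta|^2\de|\nabla\chi|\Big)\de t .
\end{multline}
\end{enumerate}
It is a \emph{$BV$ solution} if the left-hand side of \eqref{eq:weak} always vanishes.
\end{definition}

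The surface integrals are Borel functions of $t$, being differences of lower semicontinuous ones. For a smooth set, $\dive\nabla^\perp\zeta=0$ gives
\[
\int_{\partial\Omega}n_\Omega\cdot S_\zeta n_\Omega\de s=-\int_{\partial\Omega}\tau\cdot\partial_s\nabla^\perp\zeta\de s=\int_{\partial\Omega}k\,\partial_s\zeta\de s=-\int_{\partial\Omega}\zeta\,\partial_sk\de s .
\]
Thus, for smoothly evolving sets, the left-hand side of \eqref{eq:weak} vanishes for all $\zeta$ and $T'$ exactly when \eqref{eq:flow} holds.

\begin{theorem}[Convergence to generalized solutions]\label{thm:conv}
Consider smooth solutions of \eqref{eq:CS} on $[0,T]$, with $\eps\to0$ and bounded initial energies. Then the following holds along a subsequence.
\begin{enumerate}
\item \emph{(Compactness).} We have $E_\eps\to\mathcal E$ and $\sup_{t}\|\rho_\eps(t)-\chi(t)\|_{L^1}\to0$, for some $\mathcal E\ge0$ and $\chi\in C^{1/3}([0,T];L^1(\T))$.
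\item \emph{(Limit evolution).} The map $\chi$ is a generalized $BV$ solution with energy $\mathcal E$. If $\mathcal D=0$ almost everywhere, it is a $BV$ solution.
\end{enumerate}
\end{theorem}

The equations enter only through the following conservation laws. The second is a local form of the vorticity balance; compare \cite{MN}.

\begin{lemma}[Conservation laws]\label{lem:cons}
Along a smooth solution of \eqref{eq:CS}, the energy $E_\eps$ is constant, and $q_\eps:=\rho-2\eps^2\curl j$ satisfies
\begin{equation}\label{eq:vorticity}
\frac{\mathrm d}{\mathrm dt}\int_{\T}q_\eps\zeta\de x=\int_{\T}q_\eps\,\partial_t\zeta\de x+4\int_{\T}S_\zeta:\Pi_\eps\de x
\end{equation}
for every smooth $\zeta$.
\end{lemma}

\begin{proof}
Set $F=\partial_tA-\nabla A_0$, so that $[D_t,D_m]=-iF_m$, and recall $[D_1,D_2]=-i\curl A$. The first equation of \eqref{eq:CS} reads $\eps D_t\psi=iZ$, with $Z=D\cdot D\psi+\kappa\eps^{-2}(1-\rho)\psi$. It implies
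\begin{equation}\label{eq:mass}
\eps\,\partial_t\rho+2\dive j=0
\end{equation}
and
\[
\frac{\mathrm d}{\mathrm dt}\int_{\T}|D\psi|^2+\frac\kappa{2\eps^2}(1-\rho)^2\de x=-2\int_{\T}\re(\bar ZD_t\psi)+F\cdot j\de x .
\]
Both terms on the right vanish pointwise. Since $\int\rho\de x$ is also constant, so is $E_\eps$.

Commuting covariant derivatives gives
\begin{align*}
\partial_tj&=2\im(\overline{D_t\psi}D\psi)+\nabla\im(\bar\psi D_t\psi)-\rho F,\\
\re(\overline{D\cdot D\psi}\,D\psi)&=\eps^{-1}\dive\Pi_\eps-\tfrac12\nabla|D\psi|^2+(\curl A)\,j^\perp .
\end{align*}
Moreover, $\eps\im(\overline{D_t\psi}D\psi)=-\re(\bar ZD\psi)$, and $(1-\rho)\re(\bar\psi D\psi)$ is a gradient. Hence, for some function $p$,
\[
\eps\,\partial_tj+\frac2\eps\dive\Pi_\eps+\nabla p=-2(\curl A)\,j^\perp-\eps\rho F=-\frac1{\eps^2}j^\perp ,
\]
where the last step uses the other two equations of \eqref{eq:CS}. We take the curl and use $\curl j^\perp=\dive j$ and \eqref{eq:mass}. This gives $\partial_tq_\eps=4\curl\dive\Pi_\eps$, whose weak form is \eqref{eq:vorticity}.
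\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
\textit{Step 1 (Compactness).}
We may assume that $E_\eps\to\mathcal E$. By conservation of energy and \eqref{eq:coercive}, uniformly in time,
\[
\|\rho_\eps\|_{L^1}+\|\Pi_\eps\|_{L^1}\le C,\qquad \|j_\eps\|_{L^1}\le C\eps^{-1/2}.
\]
Consequently
\begin{equation}\label{eq:q}
\Big|\int_{\T}(q_\eps-\rho_\eps)\zeta\de x\Big|\le C\eps^{3/2}\|\nabla\zeta\|_\infty .
\end{equation}
For $\zeta$ independent of time, \eqref{eq:vorticity} shows that $t\mapsto\int q_\eps\zeta\de x$ has Lipschitz constant at most $C\|\nabla^2\zeta\|_\infty$. By the Arzel\`a--Ascoli theorem, along a subsequence $\int\rho_\eps(t)\zeta\de x$ converges uniformly in $t$ for every smooth $\zeta$. Call the limiting distribution $\chi(t)$.

If $t_\eps\to t$, then $\rho_\eps(t_\eps)\to\chi(t)$ in distributions. By Theorem \ref{thm:gamma}, the convergence holds in $L^1$, we have $\chi(t)\in BV(\T;\{0,1\})$, and $\sigma P(\chi(t))\le\mathcal E$. Mollifying at scale $r$ gives
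\[
\|\chi(t)-\chi(t')\|_{L^1}\le Cr+Cr^{-2}|t-t'| .
\]
The choice $r=|t-t'|^{1/3}$ yields the H\"older bound. As the sequence $t_\eps$ was arbitrary, the convergence in $L^1$ is uniform in time.

\textit{Step 2 (Motion law).}
Integrate \eqref{eq:vorticity} over $(0,T')$. By Step 1 and \eqref{eq:q}, the left-hand side of \eqref{eq:weak} is at most
\[
\limsup_{\eps\to0}\ 4\int_0^{T'}\Big|\int_{\T}S_\zeta:\Pi_\eps\de x-\frac\sigma2\int_{\T}n\cdot S_\zeta n\de|\nabla\chi|\Big|\de t .
\]
The integrand is bounded uniformly in $t$ and $\eps$. Fatou's lemma for upper limits and Theorem \ref{thm:var}, applied at each time, give \eqref{eq:weak}. If $\mathcal D=0$ almost everywhere, replace $\zeta$ by $\eta\zeta$, divide by $\eta$ and let $\eta\to0$.
\end{proof}

\section{Weak-strong uniqueness for the mKdV curve flow}\label{sec:ws}

A \emph{strong solution} of \eqref{eq:flow} is a smoothly varying family of smooth sets $\Omega(t)$, $t\in[0,T]$, that satisfies \eqref{eq:flow}. We write $\Gamma(t)=\partial\Omega(t)$ and denote by $d$ the signed distance to $\Gamma(t)$, positive in $\Omega(t)$. Each component $\Gamma_i(t)$ has constant length $L_i$, since $\int_{\Gamma_i}kV\de s=0$. We set $L=\sum_iL_i$.

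Every smooth set generates a strong solution until its boundary first touches itself. Indeed, the periodic mKdV equation has global smooth solutions \cite{Bourgain}, and each curve is recovered from its curvature through $\partial_t\gamma=2\sigma(\partial_sk\,n_\Omega+\frac12k^2\tau)$, see \cite{GP}. The quantity $\int_{\Gamma_i}(k-2\pi/L_i)^2\de s$ is conserved. Hence a curve that is $C^2$-close to a small circle remains embedded for all time.

In contrast with the calibrations of \cite{FHLS}, the velocity field below is determined by the extension of the normal.

\begin{definition}[Calibration for the mKdV curve flow]\label{def:cal}
Let $\xi\in C^\infty(\T\times[0,T];\R^2)$, and set $\zeta:=\dive\xi$ and $B:=-2\sigma\nabla^\perp\zeta$. We call $\xi$ a calibration of a strong solution if the following holds.
\begin{itemize}
\item[i)] \emph{(Extension of the normal).} We have $\xi=n_\Omega$ on $\Gamma(t)$, and $|\xi|\le1-cd^2$.
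\item[ii)] \emph{(No strain on the interface).} We have $|S_\zeta|\le C|d|$.
\item[iii)] \emph{(Approximate transport).} We have
\[
\big|\partial_t\xi+(B\cdot\nabla)\xi+(\nabla B)^{\mathsf T}\xi\big|\le C|d|,\qquad
\big|(\partial_t+B\cdot\nabla)|\xi|^2\big|\le Cd^2 .
\]
\end{itemize}
\end{definition}

Lemma \ref{lem:cal} below shows that every strong solution has a calibration. Given one, we define the \emph{relative energy} of a generalized $BV$ solution by
\begin{equation}\label{eq:rel}
\Erel(t):=\mathcal D(t)+\sigma\int_{\T}(1-\xi\cdot n)\de|\nabla\chi(t)|=\mathcal E+\sigma\int_{\T}\chi(t)\,\zeta(t)\de x .
\end{equation}
Since $2(1-\xi\cdot n)=|n-\xi|^2+1-|\xi|^2$, property i) gives
\begin{equation}\label{eq:relcoercive}
\mathcal D+\int_{\T}\big(|n-\xi|^2+d^2\big)\de|\nabla\chi|\le C\Erel .
\end{equation}

\begin{theorem}[Weak-strong uniqueness and stability]\label{thm:ws}
Let $\Omega(t)$, $t\in[0,T]$, be a strong solution with calibration $\xi$. There is a constant $C$ such that every generalized $BV$ solution $\chi$ with energy $\mathcal E$ satisfies, for all $t\in[0,T]$,
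\begin{align}
\Erel(t)&\le e^{Ct}\Erel(0),\label{eq:gronwall}\\
\|\chi(t)-\chi_{\Omega(t)}\|_{L^1}^2&\le C\big(\Erel(0)+|\mathcal E-\sigma L|\big).\label{eq:L1}
\end{align}
In particular, if $\chi(0)=\chi_{\Omega(0)}$ and $\mathcal E=\sigma L$, then $\chi(t)=\chi_{\Omega(t)}$ for all $t$.
\end{theorem}

Together with Theorem \ref{thm:conv}, this yields the main result.

\begin{theorem}[Convergence to the mKdV curve flow]\label{thm:main}
Let $|\kappa|<1$, and let $\Omega(t)$, $t\in[0,T]$, be a strong solution of \eqref{eq:flow} with perimeter $L$. Let $\Delta\ge0$, and consider smooth solutions of \eqref{eq:CS} on $[0,T]$ whose initial data satisfy
\[
\rho_\eps(0)\to\chi_{\Omega(0)}\ \text{ in }L^1(\T),\qquad \limsup_{\eps\to0}E_\eps\le\sigma L+\Delta .
\]
Then \eqref{eq:main} holds, with $C$ depending only on $\kappa$ and the strong solution. Smooth admissible data with $\Delta=0$ exist, and for all such data $\rho_\eps(t)\to\chi_{\Omega(t)}$ in $L^1$, uniformly on $[0,T]$.
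\end{theorem}

\subsection{Intermediate result: Existence of calibrations}

\begin{lemma}\label{lem:cal}
Every strong solution of \eqref{eq:flow} has a calibration.
\end{lemma}

\begin{proof}
Near $\Gamma(t)$ we use the coordinates $x=\gamma(s)+d\,n_\Omega(s)$, in which the Laplacian of $d$ equals $-k/(1-kd)$. We first choose $\zeta$ and then solve $\dive\xi=\zeta$.

\textit{Step 1 (The stream function).}
Let $K:=1+\frac32\max k^2$, the maximum being taken over all components and times. Near $\Gamma(t)$ define
\begin{gather*}
\zeta:=\zeta_0+\zeta_1d+\tfrac12\zeta_2d^2,\\
\zeta_0:=-k,\qquad \zeta_1:=\tfrac12k^2-K,\qquad \zeta_2:=\partial_s^2\zeta_0-k\zeta_1 .
\end{gather*}
On $\Gamma(t)$ we have $\nabla\zeta=\partial_s\zeta_0\,\tau+\zeta_1n_\Omega$. Differentiating in $s$ gives
\[
(\nabla^2\zeta)\tau=(\partial_s^2\zeta_0-k\zeta_1)\tau+(k\,\partial_s\zeta_0+\partial_s\zeta_1)n_\Omega=\zeta_2\tau .
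\]
Also $n_\Omega\cdot(\nabla^2\zeta)n_\Omega=\zeta_2$. Therefore $\nabla^2\zeta=\zeta_2\,\mathrm{Id}$, and $S_\zeta=0$ on $\Gamma(t)$.

\textit{Step 2 (The extension of the normal).}
Set
\[
f(s,d):=\frac1{1-kd}\Big(1+\int_0^d(1-kr)\,\zeta(s,r)\de r\Big).
\]
Then $\dive(f\nabla d)=\partial_df-kf/(1-kd)=\zeta$. At $d=0$ this gives
\[
f=1,\qquad\partial_df=0,\qquad\partial_d^2f=\zeta_1+k^2\le-1 .
\]
Hence there is $r_0>0$, independent of $t$, such that the coordinates are valid and $0<f\le1-d^2/4$ for $|d|\le r_0$. Choose $\vartheta\in C_c^\infty((-r_0,r_0);[0,1])$ equal to $1$ near $0$, and put $\xi:=\vartheta(d)f\nabla d$. Then i) holds. The divergence of $\xi$ agrees near $\Gamma(t)$ with the function of Step 1, so ii) holds too.

\textit{Step 3 (Transport).}
It suffices to check iii) near $\Gamma(t)$. On $\Gamma(t)$ we have $B\cdot n_\Omega=-2\sigma\partial_s\zeta_0=V=-\partial_td$. Thus $u:=\partial_td+B\cdot\nabla d$ vanishes there, and so does the tangential component of
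\[
\nabla u=\partial_t\nabla d+(B\cdot\nabla)\nabla d+(\nabla B)^{\mathsf T}\nabla d .
\]
Since $|\nabla d|=1$, the normal component is $n_\Omega\cdot(\nabla B)n_\Omega$, which vanishes by ii). So $\nabla u=O(|d|)$ and $u=O(d^2)$. Both $\xi-\nabla d$ and $1-|\xi|^2$ are smooth multiples of $d^2$, and iii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ws} (Weak-strong uniqueness and stability)}

\begin{proof}
\textit{Step 1 (Testing the motion law).}
Let $\Sigma:=-2\sigma S_\zeta$ be the symmetric part of $\nabla B$. Fix $\eta>0$ with $\eta|S_\zeta|\le1$, and apply \eqref{eq:weak} to $\eta\zeta$. By ii) and \eqref{eq:relcoercive}, its right-hand side is at most $C\int_0^{T'}\Erel\de t$. Using \eqref{eq:rel} and $\partial_t\zeta=\dive\partial_t\xi$, we obtain
\begin{multline}\label{eq:step1}
\Erel(T')-\Erel(0)\\
\le-\sigma\int_0^{T'}\!\!\int_{\T}\big(n\cdot\partial_t\xi+n\cdot\Sigma n\big)\de|\nabla\chi|\de t+C\int_0^{T'}\Erel\de t .
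\end{multline}

\textit{Step 2 (Cancellation of the linear terms).}
The vector field $Y:=(B\cdot\nabla)\xi-(\xi\cdot\nabla)B$ satisfies
\[
\dive Y=B\cdot\nabla\zeta-\xi\cdot\nabla\dive B=0,
\]
because $B$ is a multiple of $\nabla^\perp\zeta$. We may therefore add $n\cdot Y$ to the integrand in \eqref{eq:step1}. Set $R:=\partial_t\xi+(B\cdot\nabla)\xi+(\nabla B)^{\mathsf T}\xi$. Then
\[
\partial_t\xi+Y=R-2\Sigma\xi,\qquad \xi\cdot R=\tfrac12(\partial_t+B\cdot\nabla)|\xi|^2+\xi\cdot\Sigma\xi ,
\]
and hence
\[
n\cdot(\partial_t\xi+Y)+n\cdot\Sigma n=(n-\xi)\cdot R+(n-\xi)\cdot\Sigma(n-\xi)+\tfrac12(\partial_t+B\cdot\nabla)|\xi|^2 .
\]
By iii), this is bounded in absolute value by $C(|n-\xi|^2+d^2)$. Now \eqref{eq:relcoercive} and Gronwall's lemma give \eqref{eq:gronwall}.

\textit{Step 3 (The $L^1$ estimate).}
Put $\Delta_0:=\Erel(0)+|\mathcal E-\sigma L|$. The left-hand side of \eqref{eq:L1} is at most $1$, so we may assume that $\Delta_0$ is small. In particular, $P(\chi(t))\le C$.

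On each component $U$ of $\T\setminus\Gamma(t)$ we have the weighted Poincar\'e inequality
\[
\min_{m\in\R}\int_U|v-m|\de x\le C\int_U|d|\de|\nabla v|,\qquad v\in BV(U),
\]
see \cite{BS}. It follows from the usual Poincar\'e inequality away from $\partial U$ and integration along normal segments in a collar, and its constant is uniform in $t$. For $v=\chi(t)$ the minimum is attained at $m=0$ or $m=1$. By the Cauchy--Schwarz inequality, \eqref{eq:relcoercive} and \eqref{eq:gronwall}, we thus find a $\{0,1\}$-valued function $\bar\chi$, constant on each $U$, with
\[
\|\chi(t)-\bar\chi\|_{L^1}\le C\sqrt{\Delta_0}.
\]

Let $m_i\in\{-1,0,1\}$ be the jump of $\bar\chi$ across $\Gamma_i(t)$ in the direction $n_\Omega$. Then $\int\bar\chi\zeta\de x=-\sum_im_iL_i$. On the other hand, \eqref{eq:rel} gives $\int\chi\zeta\de x=-L+O(\Delta_0)$. Therefore
\[
\sum_i(1-m_i)L_i\le C\sqrt{\Delta_0}.
\]
For small $\Delta_0$ this forces $m_i=1$ for all $i$, that is, $\bar\chi=\chi_{\Omega(t)}$.
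\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (Convergence to the mKdV curve flow)}

\begin{proof}
Take a sequence $\eps\to0$ realizing the upper limit in \eqref{eq:main}. By Theorem \ref{thm:conv}, a subsequence converges in $L^1$, uniformly in time, to a generalized $BV$ solution $\chi$. It satisfies $\chi(0)=\chi_{\Omega(0)}$ and $\sigma L\le\mathcal E\le\sigma L+\Delta$. For the calibration of Lemma \ref{lem:cal} we have $\Erel(0)=\mathcal E-\sigma L\le\Delta$, so \eqref{eq:L1} gives \eqref{eq:main}. Data with $\Delta=0$ are provided by Theorem \ref{thm:gamma}(3).
\end{proof}

\appendix
\section{Existence of well-prepared data}\label{sec:rec}

We prove Theorem \ref{thm:gamma}(3). To glue configurations without violating the Gauss law, we use a gauge in which the potential is determined by $\psi$. Let $I$ be a compact interval or a circle. A \emph{wall} is a Lipschitz function $u:I\times\R\to\mathbb C$ that equals $1$ above some height and $0$ below some height. We equip it with the potential
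\[
A[u]:=\Big(\frac12\int_{x_2}^\infty\big(1-|u(x_1,r)|^2\big)\de r,\ 0\Big).
\]
Its energy is the integral of the density \eqref{eq:density} with $\eps=1$, which we denote by $e$. Smooth walls are $1$-admissible. On each vertical line, $A[u]$ depends only on the values of $u$ on that line. Walls with matching traces can therefore be placed side by side, and their energies add.

\begin{proof}[Proof of Theorem \ref{thm:gamma}(3)]
Fix $\eta\in(0,\frac18)$. The constants $C$ below do not depend on $\eta$, while $C_\eta$ may. In Steps 1--3 we construct a wall over an interval $I$ with equal traces at the two ends and with energy at most $(\sigma+C\eta)|I|$.

\textit{Step 1 (Choice of four lines).}
Take a sequence attaining \eqref{eq:sigma}, with energies converging to $\sigma$. By Lemma \ref{lem:local}, its energy in $Q\cap\{|x_2|\ge\eta\}$ tends to $0$. Rescale it to $1$-admissible configurations $(\psi,A)$ on $\ell Q$, where $\ell=1/\eps\to\infty$. Their energy is $\sigma\ell+o(\ell)$.

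By averaging, there are heights $H_\pm$ with $\pm H_\pm\in(\eta\ell,2\eta\ell)$ such that
\begin{equation}\label{eq:lines}
\int_{\{x_2=H_\pm\}}e\de x_1\to0 ,
\end{equation}
and such that the means of $|\rho-1|$ on the upper line and of $\rho$ on the lower line tend to $0$. By \eqref{eq:coercive}, the oscillation of $\Theta(\rho)$ on these lines tends to $0$. Hence $\rho\to1$ uniformly on the upper line, and $\rho\to0$ uniformly on the lower one.

Similarly, there are $a_\pm$ with $\pm a_\pm\in(\frac\ell2-\eta\ell,\frac\ell2)$ and $\int_{\{x_1=a_\pm\}}e\de x_2\le C/\eta$. These vertical lines cross the upper line, so $\rho\le C_\eta$ on them.

We also need the bound
\begin{equation}\label{eq:column}
\sup_{x_1}\int_{-\ell/2}^{\ell/2}\rho\de x_2\le C\ell .
\end{equation}
The function $v=(|\psi|-1)_+$ satisfies $\|v\|_{L^2}^2+\|\nabla v\|_{L^2}^2\le C\ell$ by \eqref{eq:coercive}. Thus $\int v^2\de x_2\le\ell^{-1}\|v\|_{L^2}^2+2\|v\|_{L^2}\|\nabla v\|_{L^2}\le C\ell$ on every vertical line, which gives \eqref{eq:column}.

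\textit{Step 2 (Extension at the top and bottom).}
Choose a gauge on $\ell Q$ with $A_2=0$ and with $\psi>0$ on the upper line. On that line $|D_1\psi|^2=|\partial_1\psi|^2+A_1^2\psi^2$. By \eqref{eq:lines}, the traces of $\psi-1$, $\partial_1\psi$ and $A_1$ there tend to $0$ in $L^2$. On the lower line, $\psi$ and $D_1\psi$ tend to $0$ in $L^2$.

Define a wall $\tilde\psi$ over $[a_-,a_+]$ as follows. It equals $\psi$ for $H_-\le x_2\le H_+$, it equals $1$ for $x_2\ge H_++1$ and $0$ for $x_2\le H_--1$, and it is affine in $x_2$ in the two remaining strips. In the upper strip, $|A[\tilde\psi]|\le C|\psi(x_1,H_+)-1|$, so the energy there is $o(1)$.

For $H_-\le x_2\le H_+$, the Gauss law gives $A_1[\tilde\psi]=A_1+\beta(x_1)$. Evaluating at $x_2=H_+$ shows that $\|\beta\|_{L^2}\to0$. By \eqref{eq:column}, $\int\rho\beta^2\de x=o(\ell)$ on this rectangle. By the Cauchy--Schwarz inequality, the energy of $\tilde\psi$ there is at most $\sigma\ell+o(\ell)$.

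In the lower strip, $|A_1[\tilde\psi]-A_1(x_1,H_-)|\le|\beta|+1$. The energy density is therefore at most $C(|D_1\psi|^2+|\psi|^2)(x_1,H_-)+C\beta^2$, whose integral is $o(1)$.

\textit{Step 3 (Extension at the sides).}
We treat the right side, the left one being analogous. Let $p(x_2):=\tilde\psi(a_+,x_2)$ and $f(x_2):=\min\{1,(x_2-H_+)_+\}$. For $z=x_1-a_+\in[0,1]$ set
\[
u:=(1-z)p+zf,\qquad \phi(x):=\int_{a_+}^{x_1}A_1[u](r,x_2)\de r,\qquad \tilde\psi:=u\exp(i\phi).
\]
This is a wall, since $\phi=0$ for $x_2\ge H_++1$, and $A[\tilde\psi]=A[u]$. The phase removes the potential from the horizontal derivative:
\[
|D_1\tilde\psi|=|\partial_1u|,\qquad |D_2\tilde\psi|\le|\partial_2u|+|u||\partial_2\phi|,\qquad |\partial_2\phi|\le C(1+|p|^2).
\]
The energy density in this strip is thus at most $C(1+|p|^6+|p'|^2)$, and it vanishes unless $H_--1\le x_2\le H_++1$. Since $|p|\le C_\eta$, we have $|p|^6\le C+C_\eta w(|p|^2)$. By the choice of $a_+$, the energy of the strip is at most $C\eta\ell+C_\eta$.

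The trace at $x_1=a_++1$ is $f\exp(i\phi)$. It differs from $f$ only for $H_+\le x_2\le H_++1$, where its Lipschitz norm is at most $C$. We interpolate affinely to $f$ over one more unit of length, at cost $C$.

The resulting wall has trace $f$ at both ends, width $|I|\ge(1-2\eta)\ell$, and energy at most $(\sigma+C\eta)\ell+o(\ell)$. We fix $\ell$ so large that its energy is at most $(\sigma+C\eta)|I|$.

\textit{Step 4 (Bending the wall).}
Now let $\eps$ be any small number, and let $\Gamma_i$ be a component of $\partial\Omega$, of length $L_i$. Over a circle of length $L_i/\eps$, place as many copies of the wall as fit, and fill the rest with $f$. Mollify at a scale so small that the energy changes by at most $1$. After rescaling, we have a bounded $\eps$-admissible configuration on $(\R/L_i\Z)\times\R$ with energy at most $(\sigma+C\eta)L_i+C_\eta\eps$. It equals $(1,0)$ for $x_2\ge C_\eta\eps$, and $\psi=0$ for $x_2\le-C_\eta\eps$. We translate all these configurations in $x_2$ by a number $y_\eps\in[0,4\pi\eps^2/L]$, chosen in Step 5, where $L=\sum_iL_i$.

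Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and set $y:=d-kd^2/2$. For small $r>0$, the coordinates $(s,y)$ map a collar of $\Gamma_i$ onto $(\R/L_i\Z)\times(-2r,2r)$. They have Jacobian determinant $1$, and their differential is a rotation up to $O(|y|)$. By Remark \ref{rem:pullback}, pulling back preserves the Gauss law and changes the energy by at most $C_\eta\eps$.

Extend by $(1,0)$ to the rest of $\Omega$. Outside $\Omega$, extend $\psi$ by $0$ and cut $A$ off smoothly within $\{-2r<y<-r\}$. We obtain a configuration on the trivial bundle over $\T$ with
\[
\rho_\eps\to\chi_\Omega\text{ in }L^1,\qquad \limsup_{\eps\to0}\int_{\T}e_\eps\de x\le(\sigma+C\eta)L .
\]

\textit{Step 5 (The Gauss law in the vacuum).}
The error $g:=(1-\rho_\eps)/(2\eps^2)-\curl A$ has compact support in the fixed open set $U:=\T\setminus(\Omega\cup\{|y|\le r/2\})$, on which $\psi=0$. Let $U_1,\dots,U_m$ be the components of $U$. The translation by $y_\eps$ changes $\int g\de x$ by $Ly_\eps/(2\eps^2)$, so we can choose it such that $\int g\de x\in2\pi\Z$. There are then integers $N_l$ for which the numbers $\theta_l:=\int_{U_l}g\de x-2\pi N_l$ satisfy $\sum_l\theta_l=0$ and $|\theta_l|\le2\pi m$.

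Fix $\varphi_l\in C_c^\infty(U_l)$ with integral $1$. Since $\sum_l\theta_l\varphi_l$ has mean zero, it is the curl of a smooth vector field $a$ on $\T$, bounded uniformly in $\eps$. The remainder $g-\curl a$ has compact support in $U$ and integral $2\pi N_l$ over $U_l$. It is therefore the curvature of a unitary connection on a line bundle which, together with the connection, is trivial outside a compact subset of $U$. Indeed, after subtracting the curl of a field compactly supported in $U_l$, the remainder is a radial function supported in a small disk. Around that disk its potential is $N_l\nabla\arg$, which is removed by the transition function $\exp(iN_l\arg)$.

Take the tensor product with this bundle, and add $a$ to the potential. The new configuration is $\eps$-admissible on $\T$ and has the same density $\rho_\eps$. Its covariant derivative has changed only by $-ia\psi$, so the energy has changed by $O(\sqrt\eps)$. By Lemma \ref{lem:density}, $\limsup E_\eps\le(\sigma+C\eta)L$. Letting $\eta\to0$ sufficiently slowly as $\eps\to0$ and using Theorem \ref{thm:gamma}(2) completes the proof.
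\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BS} H.~P. Boas and E.~J. Straube, \emph{Integral inequalities of Hardy and Poincar\'e type}, Proc. Amer. Math. Soc., 103 (1988), pp.~172--176.

\bibitem{Bog} E.~B. Bogomolny, \emph{The stability of classical solutions}, Sov. J. Nucl. Phys., 24 (1976), pp.~449--454.

\bibitem{Bourgain} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II. The KdV-equation}, Geom. Funct. Anal., 3 (1993), pp.~209--262.

\bibitem{CGZ} A.~Cosenza, M.~Goldman, and A.~Zilio, \emph{A $\Gamma$-convergence result for 2D type-I superconductors}, preprint, 2025.

\bibitem{Dem} S.~Demoulini, \emph{Global existence for a nonlinear Schroedinger--Chern--Simons system on a surface}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, 24 (2007), pp.~207--225.

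\bibitem{DS} S.~Demoulini and D.~Stuart, \emph{Adiabatic limit and the slow motion of vortices in a Chern--Simons--Schr\"odinger system}, Comm. Math. Phys., 290 (2009), pp.~597--632.

\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux, and T.~M. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow: Weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478.

\bibitem{FLS} J.~Fischer, T.~Laux, and T.~M. Simon, \emph{Convergence rates of the Allen--Cahn equation to mean curvature flow: A short proof based on relative entropies}, SIAM J. Math. Anal., 52 (2020), pp.~6222--6233.

\bibitem{FM} J.~Fischer and A.~Marveggio, \emph{Quantitative convergence of the vectorial Allen--Cahn equation towards multiphase mean curvature flow}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, 41 (2024), pp.~1117--1178.

\bibitem{FoM} I.~Fonseca and S.~M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal., 23 (1992), pp.~1081--1098.

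\bibitem{GP} R.~E. Goldstein and D.~M. Petrich, \emph{The Korteweg--de Vries hierarchy as dynamics of closed curves in the plane}, Phys. Rev. Lett., 67 (1991), pp.~3203--3206.

\bibitem{JS} R.~L. Jerrard and D.~Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc., 17 (2015), pp.~1487--1515.

\bibitem{LM} S.~Luckhaus and L.~Modica, \emph{The Gibbs--Thompson relation within the gradient theory of phase transitions}, Arch. Rational Mech. Anal., 107 (1989), pp.~71--83.

\bibitem{LS} S.~Luckhaus and T.~Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations, 3 (1995), pp.~253--271.

\bibitem{Ma} K.~K.~W. Ma, \emph{An effective string theory toolbox for quantum Hall interfaces I: Worldsheet kinematics and constraint structure}, arXiv:2608.06097.

\bibitem{Manton} N.~S. Manton, \emph{First order vortex dynamics}, Ann. Physics, 256 (1997), pp.~114--131.

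\bibitem{MN} N.~S. Manton and S.~M. Nasir, \emph{Conservation laws in a first-order dynamical system of vortices}, Nonlinearity, 12 (1999), pp.~851--865.

\bibitem{Modica} L.~Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal., 98 (1987), pp.~123--142.

\bibitem{SS} E.~Sandier and S.~Serfaty, \emph{A product-estimate for Ginzburg--Landau and corollaries}, J. Funct. Anal., 211 (2004), pp.~219--244.

\bibitem{Terng} C.-L. Terng, \emph{Dispersive geometric curve flows}, arXiv:1411.2065.

\bibitem{TY} O.~T\"urker and K.~Yang, \emph{String-like theory of quantum Hall interfaces}, arXiv:2209.01001.

\bibitem{WD} C.~Wexler and A.~T. Dorsey, \emph{Contour dynamics, waves, and solitons in the quantum Hall effect}, Phys. Rev. B, 60 (1999), 10971; arXiv:cond-mat/9905042.

\bibitem{ZHK} S.~C. Zhang, T.~H. Hansson, and S.~Kivelson, \emph{Effective-field-theory model for the fractional quantum Hall effect}, Phys. Rev. Lett., 62 (1989), pp.~82--85.

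\bibitem{Zhao} J.~Zhao, \emph{The Cauchy problem for Manton's Chern--Simons--Schr\"odinger equation}, arXiv:2609.13096.

\end{thebibliography}

\end{document}
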